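\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\tchi}{\tilde{\chi}}

\begin{document}
\title[The triangular Hilbert transform along polynomial curves]{Uniform $L^{p}$ estimates for the triangular Hilbert transform along polynomial curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
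We prove that the triangular Hilbert transform along $(t,\gamma(t))$ is bounded in the local $L^{2}$ range for every real polynomial $\gamma$, with a bound that depends on $\gamma$ only through its degree. Linear terms and quadratic resonances, as in $\gamma(t)=t+t^{2}$, are allowed.
\end{abstract}
\maketitle
{\small {\bf Keywords:} Triangular Hilbert transform; Polynomial curves; Uniform $L^{p}$ estimates; Polynomial Carleson operator; Smoothing inequalities.}

\section{Introduction}

\subsection{Background}
Let $\gamma$ be a real polynomial. For Schwartz functions $f,g$ on $\R^{2}$, the triangular Hilbert transform along the curve $(t,\gamma(t))$ is
\begin{equation}\label{defT}
T_{\gamma}(f,g)(x,y):=\mathrm{p.v.}\int_{\R}f(x+t,y)\,g(x,y+\gamma(t))\,\frac{dt}{t}.
\end{equation}
The flat case $\gamma(t)=t$ was singled out by Demeter and Thiele \cite{DT}. It contains the Carleson operator and the bilinear Hilbert transforms of all slopes (see \cite{KTZ}). The first $L^{p}$ estimates for \eqref{defT} were obtained in the presence of curvature, by Christ, Durcik and Roos.

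\begin{thm}[\cite{CDR}]\label{parabola}
If $\gamma(t)=t^{2}$, then $T_{\gamma}$ is bounded from $L^{p}(\R^{2})\times L^{q}(\R^{2})$ to $L^{r}(\R^{2})$ for $1<p,q<\infty$, $1\le r<2$ and $\frac1r=\frac1p+\frac1q$.
\end{thm}

Further curves were treated by Chen and Guo \cite{CG} and by Hsu and Lin \cite{HL}. These results do not reach the case $\gamma'(0)\neq0$, in which any bound for $T_{\gamma}$ implies the same bound in the flat case by dilation. The flat case was settled only recently, in a preprint of OpenAI (see also \cite{OAI2}).

\begin{thm}[\cite{OAI1}]\label{flat}
If $\gamma(t)=t$, then $T_{\gamma}$ is bounded from $L^{3}(\R^{2})\times L^{3}(\R^{2})$ to $L^{3/2}(\R^{2})$.
\end{thm}

A general polynomial is nearly flat at some scales and curved at others. The transition is delicate already for the less singular operator $\mathrm{p.v.}\int f(x+t)g(x+\gamma(t))\,dt/t$ on the line. There, following Li \cite{Li}, Li and Xiao \cite{LX} proved uniform bounds for polynomials without a linear term, and pointed out that a linear term makes the problem harder. Gaitan and Lie \cite{GL} allowed a linear term in the absence of quadratic resonances, and the resonant case is the subject of a very recent preprint of Lie \cite{Lie2}.

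For \eqref{defT} we know of no estimate in the literature for any nonlinear polynomial with $\gamma'(0)\neq0$. Here a new difficulty appears. If $f$ and $g$ carry the factors $e^{-iN(x+y)}$ and $e^{iN(x+y)}$, then for $\gamma(t)=t+t^{2}$ and small $t$ the integrand acquires a phase close to $N'(x+y+t)\,t^{2}$, and $N'$ is arbitrary. So the flat transform occurs together with a maximal quadratic modulation, which neither of the above theorems controls.

\subsection{Main results}
Throughout the paper the exponents lie in the local $L^{2}$ range
\begin{equation}\label{range}
2<p,q<\infty,\qquad \frac1r=\frac1p+\frac1q>\frac12 .
\end{equation}
Our main theorem covers all polynomials, uniformly in the coefficients.

\begin{thm}\label{main}
Assume \eqref{range}. For every $d$ there is a constant $C=C(d,p,q)$ such that
\[
\|T_{\gamma}(f,g)\|_{L^{r}(\R^{2})}\le C\|f\|_{L^{p}(\R^{2})}\|g\|_{L^{q}(\R^{2})}
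\]
for all real polynomials $\gamma$ of degree at most $d$. The same bound holds if the integral in \eqref{defT} is restricted to any set $\{a<|t|<b\}$.
\end{thm}

We derive it from a second theorem, which supplies the required control of maximal modulations.

\begin{thm}\label{modulated}
Assume \eqref{range}, and let $\iota$ run over a finite set. Let $\Phi_{\iota}$ be real polynomials on $\R^{3}$ of degree at most $d$, and let $w_{\iota}\in C_{c}^{\infty}(\R\setminus\{0\})$ satisfy $\|\widehat{w_{\iota}}\|_{1}\le1$. Then
\begin{multline*}
\Big\|\sum_{\iota}\int f_{\iota}(x+t,y)g_{\iota}(x,y+t)e^{i\Phi_{\iota}(x,y,t)}w_{\iota}(t)\frac{dt}{t}\Big\|_{r}\\
\le C(d,p,q)\Big\|\Big(\sum_{\iota}|f_{\iota}|^{2}\Big)^{1/2}\Big\|_{p}\Big\|\Big(\sum_{\iota}|g_{\iota}|^{2}\Big)^{1/2}\Big\|_{q}.
\end{multline*}
\end{thm}

\begin{rem}
Theorem \ref{modulated} contains Theorem \ref{flat}. It also contains Lie's polynomial Carleson theorem \cite{Lie1} for exponents in $(2,\infty)$: take $f_{\iota},g_{\iota}$ to be functions of $x+y$, supported where the maximal operator selects the $\iota$-th polynomial, and cut them off to a long strip. We make no claim about exponents outside \eqref{range}, or about curves with two nonlinear components.
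\end{rem}

\subsection{Outline of the proof strategy}
The starting point is the device by which Dai and Lu \cite{DL}, following Muscalu (see \cite{MS}), estimate multi-parameter pseudo-differential operators. One restricts the output to a unit square, removes the variable coefficients there by a Fourier expansion, applies a theorem for a model operator, and adds up the squares by H\"older's inequality. In our problem the displacement $\gamma(t)-t$ plays the role of the variable coefficient. On each unit square we pass to exponential coordinates fitted to $\gamma$ and expand $f$ and $g$ into frequency windows in these coordinates. On one window the displacement acts as multiplication by a polynomial phase, so the model operator is the one in Theorem \ref{modulated}.

The expansion is valid for a limited range of frequencies and scales. Higher frequencies are handled by a smoothing inequality with an explicit threshold. It is in the tradition of \cite{Ch,CDR}, and exponential curves are a known obstruction to such inequalities (see \cite{CZ,HL}). Since a polynomial cannot be too close to an exponential curve, each frequency needs only a bounded number of expansions.

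For Theorem \ref{modulated} we sort squares and polynomials into trees. This scheme comes from proofs of Carleson's theorem and its polynomial version \cite{Fe,LT,Lie1,ZK}, and the initial stopping time is as in \cite{Ko}. On a single tree we use a matrix energy which decreases under the heat flow. This energy and Lemma \ref{energy} are not ours: to the best of our knowledge they are the method of \cite{OAI1}. We prove what we need from it, so Theorem \ref{flat} is not assumed. We then localize the method to trees whose frequency windows vary from square to square, and retain a gain in a Schatten norm of the dual function. That gain makes the sum over trees converge.

Section 2 collects notation and known results. In Section 3 we deduce Theorem \ref{main} from Theorem \ref{modulated}. In Section 4 we reduce the latter to an estimate for one tree (Proposition \ref{tree}), which is proved in Section 5.

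\section{Notations and preliminaries}

The constants $C,c>0$, and those implied by $\lesssim$, $\sim$ and $O(\cdot)$, depend only on $d,p,q$. We fix $p_{0}$ with $2<p_{0}<\min(p,q,r')$. A square $Q$ has center $c_{Q}$ and side $\ell(Q)$, and $DQ$ is its concentric dilate. If $Q$ is dyadic, $\widehat Q$ is its parent. We write $*_{1}$ and $*_{2}$ for convolution in the first and second variable, and $\|\cdot\|_{S^{a}}$ for the Schatten norm of a matrix or of an integral kernel. Thus $S^{2}$ is the Hilbert--Schmidt class and $\|\cdot\|_{S^{\infty}}$ is the operator norm.

We record three elementary inequalities. If $S$ runs over the unit lattice squares, H\"older's inequality gives
\begin{equation}\label{holder}
\Big(\sum_{S}\|f\|_{L^{p}(CS)}^{r}\|g\|_{L^{q}(CS)}^{r}\Big)^{1/r}\lesssim\|f\|_{p}\|g\|_{q}.
\end{equation}
Let $P_{W}(x):=W(1+W|x|)^{-2}$. By duality and the Hardy--Littlewood maximal theorem, for arbitrary $W_{j}>0$ and $2\le a<\infty$,
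\begin{equation}\label{dual}
\Big\|\Big(\sum_{j}P_{W_{j}}*_{1}|f_{j}|^{2}\Big)^{1/2}\Big\|_{a}\le C_{a}\Big\|\Big(\sum_{j}|f_{j}|^{2}\Big)^{1/2}\Big\|_{a},
\end{equation}
and likewise for $*_{2}$. Finally, if $\vartheta\in C_{c}^{\infty}(\R)$ is fixed and $\widehat{G_{\iota}}(\xi)=\vartheta(\xi/W-\iota)\widehat G(\xi)$, periodization and Parseval's identity give
\begin{equation}\label{windows}
\sum_{\iota\in\Z}|G_{\iota}|^{2}\lesssim P_{W}*|G|^{2}.
\end{equation}

We use the following four known results.

\begin{thm}[{\cite[Theorem 2]{CDR}; \cite{Ko} for $m=1$}]\label{twisted}
Let $m\ge1$ be an integer, and suppose that $|\partial_{\xi}^{a}\partial_{\eta}^{b}M(\xi,\eta)|\le C_{a,b}(|\xi|+|\eta|^{1/m})^{-a-mb}$ for all $a,b\ge0$. Consider the bilinear multiplier on $\R^{2}$ with symbol $M(\xi,\eta)$, where $\xi$ is the first frequency variable of $f$ and $\eta$ is the second frequency variable of $g$. It is bounded from $L^{p}\times L^{q}$ to $L^{r}$ in the range \eqref{range}, with a bound depending only on $m,p,q$ and the $C_{a,b}$.
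\end{thm}

\begin{thm}[\cite{Lit}]\label{improving}
Convolution with a bounded density on a compact smooth plane curve of nonvanishing curvature maps $L^{3/2}(\R^{2})$ to $L^{3}(\R^{2})$. The bound is uniform over families of curves with bounded derivatives and with curvature bounded below.
\end{thm}

\begin{thm}[\cite{Da}]\label{davies}
Let $|B|:=(B^{*}B)^{1/2}$. Then $\||B|-|B'|\|_{S^{3}}\le C\|B-B'\|_{S^{3}}$ for all matrices $B,B'$ of the same shape, with an absolute constant $C$.
\end{thm}
The self-adjoint case implies the general one, by passing to $\left(\begin{smallmatrix}0&B\\B^{*}&0\end{smallmatrix}\right)$.

\begin{thm}[{\cite[Proposition 2.1]{SW}}]\label{vdc}
If $P$ is a real polynomial of degree at most $N$ on $\R^{n}$ and $\|P\|$ is the sum of the absolute values of its nonconstant coefficients, then $|\int_{[0,1]^{n}}e^{iP}|\le C_{n,N}\|P\|^{-1/N}$.
\end{thm}

Applying the Cauchy--Schwarz inequality twice and then Theorem \ref{vdc}, we get, for $|a|,|b|\le1$ and real polynomials $\theta$ of degree at most $d+2$,
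\begin{equation}\label{osc}
\Big|\int_{Q}e^{i\theta(x,y)}a(x)b(y)\,dx\,dy\Big|\lesssim|Q|\Big(|Q|\sup_{Q}|\partial_{x}\partial_{y}\theta|\Big)^{-c}.
\end{equation}

\section{Reduction to a polynomially modulated variant of the flat transform}

In this section we assume Theorem \ref{modulated} and prove Theorem \ref{main}. Let $\varphi$ be smooth, even, supported in $[-2,2]$ and equal to $1$ on $[-1,1]$. Put $\phi(t):=\varphi(t)-\varphi(2t)$, $\rho_{k}(t):=\phi(2^{-k}t)/t$ and
\[
T_{k}(f,g)(x,y):=\int f(x+t,y)g(x,y+\gamma(t))\rho_{k}(t)\,dt .
\]
Any bounded number of scales is controlled by the inequalities of Minkowski and H\"older. So it suffices to bound $\sum_{k}T_{k}$ over finite intervals of integers. By translating $g$ and by continuity in the coefficients, we may assume that $\gamma(0)=0$ and $2\le\deg\gamma\le d$. Note that $t\sum_{k=k_{0}}^{k_{1}}\rho_{k}(t)$ is a difference of two dilates of $\varphi$. Up to a constant, it is therefore an admissible function $w_{\iota}$ in Theorem \ref{modulated}.

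\subsection{Regular scales}
The rational function $\gamma''/\gamma'^{2}$ is not constant, so
\[
\mathcal K:=\big(\log(\gamma''/\gamma'^{2})\big)''
\]
is a nonzero rational function. The polynomial $\mathcal N:=\gamma'^{2}\gamma''^{2}\mathcal K$ has degree at most $4d$. Fix a small $\delta=\delta(d)>0$. Call $k$ regular if no complex zero $z$ of $\gamma'\gamma''\mathcal N$ satisfies $\delta\le2^{-k}|z|\le\delta^{-1}$. All but $O(1)$ integers are regular. Hence it suffices to sum over a finite interval $\cI$ of regular integers.

Factor the three polynomials, and dilate the variable $y$ to normalize $\gamma$. For $k\in\cI$ and complex $t$ with $2^{k-3}\le|t|\le2^{k+3}$ we obtain
\[
\gamma'=t^{m-1}(1+O(\delta)),\quad \gamma''=c_{1}t^{\nu-2}(1+O(\delta)),\quad \mathcal K=c_{2}t^{n}(1+O(\delta)).
\]
Here the integers $m\ge1$, $\nu\ge2$, $n$ and the nonzero real numbers $c_{1},c_{2}$ depend only on $\cI$. We can take $\gamma'(0)=1$ if $m=1$, and $c_{1}=\gamma''(0)$ if $\nu=2$. Define
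\[
\gamma_{k}(t):=2^{-km}\gamma(2^{k}t),\qquad \beta_{k}:=|c_{1}|2^{k(\nu-m)},\qquad \kappa_{k}:=|c_{2}|2^{k(n+2)}.
\]
Put $u:=1/\gamma_{k}'$, and define $\Theta$ by $u'=\pm\beta_{k}e^{\Theta}$. Then $\Theta''(t)=4^{k}\mathcal K(2^{k}t)$. By Cauchy's estimates, $\gamma_{k}$ and its derivatives are $O(1)$ on $[-4,4]$, and for real $\frac14\le|t|\le4$,
\begin{equation}\label{Theta}
|u|\sim1,\qquad |\Theta|+|\Theta'|\lesssim1,\qquad |\Theta''|\sim\kappa_{k},\qquad |\Theta'''|\lesssim\kappa_{k}.
\end{equation}
They also give $\Theta''=(2m-\nu)t^{-2}+O(\delta)$ and $\beta_{k},\kappa_{k}\lesssim1$. If $m\ge2$, then $\nu=m$ and $\beta_{k}\sim\kappa_{k}\sim1$. If $m=1$, then $\beta_{k}\lesssim\delta$, and $|\gamma_{k}(t)-t|\lesssim\beta_{k}$ for complex $|t|\le8$.

Let $\tilde\phi\in C_{c}^{\infty}(\R\setminus\{0\})$ equal $1$ for $2^{-d-3}\le|\eta|\le2^{d+3}$. Let $f^{j}$ be obtained from $f$ by the multiplier $\phi(2^{-j}\xi)$ in the first variable, and $g^{j}$ from $g$ by the multiplier $\tilde\phi(2^{-j}\eta)$ in the second. The operator $T_{k}(f,g)-\sum_{l\ge0}T_{k}(f^{l-k},g^{l-mk})$ has symbol $M_{k}(2^{k}\xi,2^{mk}\eta)$, where
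\[
M_{k}(\xi,\eta)=\Big(1-\sum_{l\ge0}\phi(2^{-l}\xi)\tilde\phi(2^{-l}\eta)\Big)\int e^{i(\xi t+\eta\gamma_{k}(t))}\rho_{0}(t)\,dt .
\]
On the support of the first factor, outside a bounded set, we have $|\xi+\eta\gamma_{k}'(t)|\gtrsim|\xi|+|\eta|$. So the $M_{k}$ are uniformly Schwartz, and $M_{k}(0,0)=0$. Consequently $\sum_{k\in\cI}M_{k}(2^{k}\xi,2^{mk}\eta)$ satisfies the hypothesis of Theorem \ref{twisted}. It remains to estimate
\begin{equation}\label{remaining}
\sum_{k\in\cI}\sum_{l\ge0}T_{k}(f^{l-k},g^{l-mk}).
\end{equation}

\subsection{A smoothing inequality}

\begin{lem}\label{smoothing}
Let $k\in\cI$ and $|f|,|g|,|h|\le1$, with $h$ supported in $[0,1]^{2}$. Suppose that $f=\partial_{x}f_{0}$, where $f_{0}$ is smooth in $x$ and $|f_{0}|\le1/L$. Then
\[
\Big|\iiint h(x,y)f(x+t,y)g(x,y+\gamma_{k}(t))\rho_{0}(t)\,dt\,dx\,dy\Big|\lesssim(L\beta_{k}\kappa_{k})^{-1/40}.
\]
\end{lem}

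\begin{proof}
We drop the index $k$. By a partition of unity we may replace $\rho_{0}$ by a bump function on an interval of small fixed length. For small $\tau$ define $\Gamma_{\tau}(t)$ near $t$ by $\gamma(\Gamma_{\tau}(t))=\gamma(t)+\tau$. Then $\partial_{\tau}\Gamma_{\tau}=u(\Gamma_{\tau})$. Put $b:=1/\Gamma_{\tau}'-1$ and $N:=\Theta'u-u'$. Differentiating, we find
\[
\partial_{\tau}b=-\frac{u'(\Gamma_{\tau})}{\Gamma_{\tau}'},\qquad \partial_{\tau}\log\Big|\frac{u'(\Gamma_{\tau})}{\Gamma_{\tau}'}\Big|=N(\Gamma_{\tau}),\qquad N'=u\,\Theta''.
\]
Therefore $b(t)=-u'(t)\int_{0}^{\tau}\exp\big(\int_{0}^{v}N(\Gamma_{w}(t))\,dw\big)\,dv$. By \eqref{Theta},
\begin{equation}\label{bbounds}
|b|\sim|\tau|\beta,\qquad|(\log|b|)'|\lesssim1,\qquad(\log|b|)''=\Theta''+O(|\tau|\kappa).
\end{equation}
In particular $(\log|b|)''$ has constant sign and is of size $\kappa$.

Apply the Cauchy--Schwarz inequality in the two arguments of $g$. This doubles the variable $t$, and we write the second copy as $\Gamma_{\tau}(t)$. Put $z=x+t$ and $Z(x,z):=x+\Gamma_{\tau}(z-x)$. The square of our integral is then at most $C\iint|I|\,dy\,d\tau$, where $0\le y\le1$, $\tau$ is small, and
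\[
I=\iint h(x,y)\overline{h(x,y-\tau)}\,f(z,y)\,G(Z(x,z))\,a(x,z)\,dx\,dz .
\]
Here $G=\overline{f(\cdot,y-\tau)}$ and $a$ is a smooth bump function. Two more applications of the Cauchy--Schwarz inequality give
\[
|I|^{4}\lesssim\Big|\int_{\R^{4}}G(Z(x,z))\overline{G(Z(x',z))}\,\overline{G(Z(x,z'))}G(Z(x',z'))\,\tilde a\Big|,
\]
where $\tilde a$ is the corresponding product of four copies of $a$. Since $Z_{x}/Z_{z}=b(z-x)$, the vector field
\[
V:=\frac{b(z'-x')}{b(z'-x)}\partial_{x}+\partial_{x'}-b(z-x')\partial_{z}-b(z'-x')\partial_{z'}
\]
annihilates $Z(x',z)$, $Z(x,z')$ and $Z(x',z')$. Its coefficients are bounded in $C^{1}$, and
\[
J:=VZ(x,z)=\Gamma_{\tau}'(z-x)\,b(z-x')\Big(\frac{b(z-x)b(z'-x')}{b(z'-x)b(z-x')}-1\Big).
\]
By \eqref{bbounds}, $|J|\sim|\tau|\beta\kappa|x-x'||z-z'|$ and $|\nabla J|\lesssim|\tau|\beta\kappa$.

Let $0<\theta<1$. Remove, by a smooth cutoff, the region where $|x-x'|\le\theta$ or $|z-z'|\le\theta$. This costs $O(\theta)$. On the rest, write $G(Z(x,z))=J^{-1}V[\overline{f_{0}(Z(x,z),y-\tau)}]$ and integrate by parts. The other three copies of $G$ are not differentiated, so
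\[
|I|^{4}\lesssim\theta+(L|\tau|\beta\kappa\,\theta^{4})^{-1}.
\]
Thus $|I|\lesssim(L|\tau|\beta\kappa)^{-1/20}$, and we integrate in $y$ and $\tau$.
\end{proof}

We convert the lemma into operator bounds. Rescale so that $\gamma$ becomes $\gamma_{k}$, and let $L=2^{l}\ge1$. Choose $\varphi_{0}\in C_{c}^{\infty}(-1,1)$ with $\widehat{\varphi_{0}}\neq0$ on $[-2,2]$. The rescaled $f^{l-k}$ equals $L\varphi_{0}'(L\,\cdot)*_{1}\tilde f$, where the Lebesgue norms of $\tilde f$ are dominated by those of the rescaled $f^{l-k}$. For $h$ supported in a unit square, the resulting form in $(\tilde f,g,h)$ involves only values on a fixed dilate of that square. Lemma \ref{smoothing} bounds it on $L^{\infty}\times L^{\infty}\times L^{\infty}$. It is bounded on $L^{2}\times L^{2}\times L^{2}$, by the Cauchy--Schwarz inequality in $t$ and then in $(x,y)$. Interpolating to the exponents $(p_{0},p_{0},p_{0})$ and using \eqref{holder}, we get
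\begin{equation}\label{single}
\|T_{k}(f^{l-k},g^{l-mk})\|_{r}\lesssim(2^{l}\beta_{k}\kappa_{k})^{-c}\|f\|_{p}\|g\|_{q}.
\end{equation}

\subsection{The curved scales}
Let $m\ge2$. Theorem \ref{improving}, applied to the curve $(-t,\gamma_{k}(t))$, shows that the form just considered is also bounded on $L^{3/2}\times L^{3/2}\times L^{\infty}$. Interpolating with Lemma \ref{smoothing} and summing over unit squares, we obtain
\[
\|T_{k}(f^{l-k},g^{l-mk})\|_{1}\lesssim2^{-cl}\|f^{l-k}\|_{2}\|g^{l-mk}\|_{2}.
\]
So for fixed $l$ the sum over $k$ in \eqref{remaining} maps $L^{2}\times L^{2}$ to $L^{1}$ with norm $O(2^{-cl})$. On the other hand,
\[
|T_{k}(f,g)|^{2}\lesssim(P_{2^{-k}}*_{1}|f|^{2})(P_{2^{-mk}}*_{2}|g|^{2}).
\]
By \eqref{dual} and Littlewood--Paley theory, the same sum is bounded uniformly in $l$ for all input exponents in $[2,\infty)$. Interpolation gives exponential decay in $l$ in the range \eqref{range}. This bounds \eqref{remaining}.

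\subsection{The nearly flat scales}
Let $m=1$. We first fit an exponential curve to $\gamma_{k}$.

\begin{lem}\label{fit}
There are numbers $\eps_{k}$, $k\in\cI$, with $\eps_{k}/\beta_{k}$ independent of $k$, such that
\[
\beta_{k}\lesssim\eps_{k}\lesssim\delta,\qquad \kappa_{k}\gtrsim\eps_{k}^{4d+2}.
\]
The sequence $\kappa_{k}$ is nondecreasing. For each $k$ there are real numbers $\mu_{1},\mu_{2}=O(\eps_{k})$ such that, with $\psi_{i}(t):=\int_{0}^{t}e^{\mu_{i}v}dv$,
\[
E:=\psi_{2}\circ\gamma_{k}-\psi_{1}\quad\text{satisfies}\quad\|E\|_{C^{3}[-2,2]}\lesssim\beta_{k}\kappa_{k}.
\]
\end{lem}

\begin{proof}
If $\nu\ge3$, then $n=-2$ and $\kappa_{k}\sim1$, and we take $\eps_{k}=\beta_{k}$ and $\mu_{1}=\mu_{2}=0$.

Let $\nu=2$. Let $R$ be the least modulus of a zero of $\gamma'\gamma''$, and put $\eps_{k}:=2^{k}/R\le\delta$. Then $\mathcal K$ is holomorphic for $|t|<R$, so $n\ge0$. Set $U(t):=\gamma'(Rt)$ and $V(t):=\gamma''(Rt)/\gamma''(0)$. These polynomials satisfy $U(0)=V(0)=1$ and $U'=U'(0)V$, and $UV$ has a zero on the unit circle and none inside. The pairs of degree at most $d$ with these properties form a compact set. For none of them is $V/U^{2}$ constant, since $V=U^{2}$ would force $U=V=1$. By compactness the polynomial $U^{2}V^{2}(\log(V/U^{2}))''$, of degree at most $4d$, has a coefficient of size $\gtrsim1$. Its maximum on $|t|=\eps_{k}$ is thus $\gtrsim\eps_{k}^{4d}$, which gives $\kappa_{k}\gtrsim\eps_{k}^{4d+2}$. Also $\beta_{k}=|U'(0)|\eps_{k}\lesssim\eps_{k}$.

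Take $\mu_{1}:=-\Theta'(0)$ and $\mu_{2}:=\mu_{1}-\gamma_{k}''(0)$. Both are $O(\eps_{k})$. On the disc $|t|\le8$ we have $|\Theta''|\lesssim\kappa_{k}$ and $|u'|\lesssim\beta_{k}$. The function $v:=u'+\mu_{1}u-\mu_{2}$ vanishes at $0$, and $v'=u'(\Theta'-\Theta'(0))$. So $v=O(\beta_{k}\kappa_{k})$. Since $(\log u+\mu_{1}t-\mu_{2}\gamma_{k})'=v/u$, we get $\gamma_{k}'e^{\mu_{2}\gamma_{k}}=e^{\mu_{1}t}+O(\beta_{k}\kappa_{k})$. Integration and Cauchy's estimates give the bound for $E$.
\end{proof}

Now \eqref{remaining} is the sum of $T_{k}(f^{j},g^{j})$ over the pairs $(j,k)$ with $k\in\cI$ and $L:=2^{j+k}\ge1$. We divide them into three classes:
\[
\text{(A)}\ \ L\beta_{k}\le\eps_{k};\qquad \text{(B)}\ \ L\beta_{k}\kappa_{k}\ge\eps_{k}^{-1/5};\qquad\text{(C)}\ \ \text{all other pairs}.
\]
The $\eps_{k}$ grow geometrically and are less than $1$, so $\sum_{k}\eps_{k}^{c}\lesssim1$. Hence class (B) is controlled by \eqref{single}.

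In class (A) we replace $\gamma(t)$ by $t$. By Bernstein's inequality this changes each term by $O(L\beta_{k}\|f\|_{p}\|g\|_{q})$ in $L^{r}$, and these errors are summable. For fixed $j$ the admissible $k$ form an interval. So Theorem \ref{modulated}, with $\iota=j$ and $\Phi_{\iota}=0$, and Littlewood--Paley theory control class (A).

For fixed $j$, the $k$ in class (C) also form an interval $[k_{0},k_{1}]$. On it $1<L\beta_{k}/\eps_{k}\le\eps_{k}^{-C}$ by Lemma \ref{fit}, and $L\beta_{k}/\eps_{k}$ is proportional to $2^{k}$. Thus $2^{k_{1}-k_{0}}\le\eps_{k_{1}}^{-C}$. We can therefore cut $[k_{0},k_{1}]$ into $O(1)$ blocks $[k',k]$ with $2^{k-k'}\le\eps_{k}^{-1/30}$. On each block we use the localization described in Subsection 1.3.

\begin{lem}\label{block}
For such a block let $K:=\sum_{i=k'}^{k}\rho_{i}$. There are real polynomials $\Phi_{\iota}$ of degree $O(1)$ and locally finite families of functions $f_{\iota},g_{\iota}$ such that
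\[
\sum_{i=k'}^{k}T_{i}(f^{j},g^{j})-\sum_{\iota}\int f_{\iota}(x+t,y)g_{\iota}(x,y+t)e^{i\Phi_{\iota}(x,y,t)}K(t)\,dt
\]
has $L^{r}$ norm $O(\eps_{k}^{1/10}\|f\|_{p}\|g\|_{q})$. Moreover, for some $W>0$,
\[
\sum_{\iota}|f_{\iota}|^{2}\lesssim P_{W}*_{1}|f^{j}|^{2},\qquad\sum_{\iota}|g_{\iota}|^{2}\lesssim P_{W}*_{2}|g^{j}|^{2}.
\]
\end{lem}

\begin{proof}
Rescale so that $k=0$, and drop the index $k$. Then $K$ is supported in $[-2,2]$ and $\|K\|_{C^{2}}\lesssim\eps^{-1/10}$. Put $W:=\eps^{-1/2}$ and $g^{\sharp}:=|g^{j}|+L^{-1}|\partial_{y}g^{j}|$, so that $\|g^{\sharp}\|_{q}\lesssim\|g\|_{q}$. By translation invariance and \eqref{holder}, it suffices to treat $(x,y)\in[0,1]^{2}$, with a pointwise error
\begin{equation}\label{err}
O\big(\eps^{1/10}\|f^{j}(\cdot,y)\|_{L^{2}[-8,8]}\|g^{\sharp}(x,\cdot)\|_{L^{2}[-8,8]}\big).
\end{equation}

Let $Z_{1}(x,y):=e^{\mu_{2}y}\psi_{1}(x)$ and $Z_{2}(x,y):=e^{\mu_{1}x}\psi_{2}(y)$. Define compactly supported functions $F=F_{y}$ and $G=G_{x}$ by
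\[
F(Z_{1}(x',y))=\varphi(x'/4)f^{j}(x',y),\qquad G(Z_{2}(x,y'))=\varphi(y'/4)g^{j}(x,y').
\]
With $a:=e^{\mu_{1}x+\mu_{2}y}$, the value of our operator at $(x,y)$ is
\[
\int F\big(Z_{1}(x,y)+a\psi_{1}(t)\big)\,G\big(Z_{2}(x,y)+a\psi_{1}(t)+aE(t)\big)K(t)\,dt .
\]
Choose $\vartheta\in C_{c}^{\infty}(-1,1)$ with $\sum_{\iota\in\Z}\vartheta(\cdot-\iota)=1$. Define
\[
\widehat{G_{\iota}}(\eta):=\vartheta(\eta/W-\iota)\widehat G(\eta),\qquad \widehat{F_{\iota}}(\xi):=\varphi\big((\xi/W+\iota)/2\big)\widehat F(\xi).
\]
We make four approximations, each with an error of the form \eqref{err}.

First, replace $G$ by the sum of the $G_{\iota}$ over $|\iota|\le\lceil L\eps^{-1/5}/W\rceil$. The discarded part has $L^{2}$ norm $O(\eps^{1/5}L^{-1}\|G'\|_{2})$. Since we are in class (C), the remaining frequencies satisfy $|\eta|\beta\kappa\lesssim\eps^{-2/5}$ and $|\eta|\beta\le\eps^{-C}$.

Second, replace $F$ by $F_{\iota}$ in the $\iota$-th term. The total change is a bilinear form in $\widehat F(\xi)$ and $\widehat G(\eta)$. Its kernel is supported where $|\xi+\eta|\ge W$, and is dominated by
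\[
\Big|\int e^{ia((\xi+\eta)\psi_{1}(t)+\eta E(t))}K(t)\,dt\Big|\lesssim\eps^{-1/10}|\xi+\eta|^{-2}.
\]
Here we integrated by parts twice, using that $\|\eta E\|_{C^{3}}\lesssim\eps^{-2/5}$ is much smaller than $W$. By Schur's test the change is $O(\eps^{2/5}\|F\|_{2}\|G\|_{2})$.

Third, let $\Delta:=Z_{2}(x,y+\gamma(t))-Z_{2}(x,y+t)=O(\beta)$, and replace
\[
G_{\iota}(Z_{2}(x,y+\gamma(t)))\quad\text{by}\quad e^{iW\iota\Delta}G_{\iota}(Z_{2}(x,y+t)).
\]
The function $e^{-iW\iota v}G_{\iota}(v)$ has spectrum in $[-W,W]$. So the difference has norm $O(\beta W\|G_{\iota}\|_{2})$ in $L^{2}([-2,2],dt)$. After summing in $\iota$ by the Cauchy--Schwarz inequality, the error is $O(\eps^{2/5}\|F\|_{2}\|G\|_{2})$.

Fourth, write $\Delta=\int_{t}^{\gamma(t)}e^{\mu_{1}x+\mu_{2}(y+v)}dv$, and replace the exponential function by its Taylor polynomial of degree $N$. This turns $W\iota\Delta$ into a polynomial $\Phi_{\iota}(x,y,t)$. The change in the phase is $O(\eps^{N-C})$, which is $O(\eps)$ for a fixed large $N$.

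Finally put $f_{\iota}(x',y):=F_{y,\iota}(Z_{1}(x',y))$ on $[-4,4]\times[0,1]$ and $g_{\iota}(x,y'):=G_{x,\iota}(Z_{2}(x,y'))$ on $[0,1]\times[-4,4]$, and extend both by zero. These supports confine the output to $[0,1]^{2}$. The square function bounds follow from \eqref{windows}, because the changes of variables are uniformly bi-Lipschitz and the supports for different unit squares have bounded overlap.
\end{proof}

For each $k$ there are $O(\log(1/\eps_{k}))$ integers $j$ with $(j,k)$ in class (C). So the errors in Lemma \ref{block} are summable over all $j$ and all blocks. We collect the functions $f_{\iota},g_{\iota}$ from all blocks into one family and apply Theorem \ref{modulated} to its finite subfamilies. Each $j$ has $O(1)$ blocks. Hence \eqref{dual} and Littlewood--Paley theory bound the two square functions by $C\|f\|_{p}$ and $C\|g\|_{q}$. This controls class (C), and Theorem \ref{main} is reduced to Theorem \ref{modulated}.

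\section{Discretization into localized tree estimates}

\subsection{A localized form}
We may assume that $f_{\iota},g_{\iota}$ and the dual function $h$ are bounded and compactly supported. Substitute $z=-x-y-t$, and compose $f_{\iota},g_{\iota}$ with linear maps. The form in Theorem \ref{modulated} becomes
\begin{equation}\label{form}
\sum_{\iota}\int_{\R^{3}}h(x,y)f_{\iota}(y,z)g_{\iota}(z,x)e^{i\Phi_{\iota}(x,y,z)}\frac{w_{\iota}(t)}{t}\,dx\,dy\,dz,
\end{equation}
where from now on $t:=x+y+z$. We identify the plane $\Pi:=\{t=0\}$ with $\R^{2}$ through $(x,y)$, and regard $h,f_{\iota},g_{\iota}$ also as functions on $\Pi$.

Let $\cP$ be the space of real polynomials $\eta(x,y)$ of degree at most $d$. Define
\[
\|\eta\|_{Q}:=|Q|\sup_{Q}|\eta|,\qquad \omega_{\eta}(x,y,z):=t^{2}\iint_{a,b\ge0,\ a+b\le1}\eta(x-at,y-bt)\,da\,db .
\]
For squares $Q'\subset Q$ and for $D\ge1$,
\begin{equation}\label{doubling}
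\|\eta\|_{Q'}\le\frac{|Q'|}{|Q|}\|\eta\|_{Q},\qquad\sup_{DQ}|\eta|\lesssim D^{d}\sup_{Q}|\eta| .
\end{equation}
Since $\omega_{\eta}=\int_{-y-z}^{x}\int_{-z-a}^{y}\eta(a,b)\,db\,da$, we have $\partial_{x}\partial_{y}\omega_{\eta}=\eta$. Put $\eta_{\iota,z}:=\partial_{x}\partial_{y}\Phi_{\iota}(\cdot,\cdot,z)\in\cP$. Then $\Phi_{\iota}-\omega_{\eta_{\iota,z}}$ is a function of $(y,z)$ plus a function of $(z,x)$. Absorbing these into $f_{\iota}$ and $g_{\iota}$, we may assume that $\Phi_{\iota}=\omega_{\eta_{\iota,z}}$.

Let $G_{s}$ be the centered Gaussian density of variance $s$. For a dyadic square $Q\subset\Pi$ let
\[
K_{Q}(x,y,z):=\int_{|Q|/4}^{|Q|}\int_{Q}G_{s}'(x-u_{0})G_{s}'(y-u_{1})G_{s}'(z-u_{2})\,du\,\sqrt s\,ds .
\]
Then $\sum_{Q}|K_{Q}|\lesssim1/|t|$, and $\sum_{Q}K_{Q}=\int_{0}^{\infty}G_{3s}'''(t)\sqrt s\,ds$ is a nonzero multiple of $1/t$. Put
\[
I_{Q}(\eta;\iota,z):=\iint h(x,y)f_{\iota}(y,z)g_{\iota}(z,x)e^{i\omega_{\eta}}K_{Q}\,dx\,dy .
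\]
For a Borel set $\mathcal S$ of pairs $(Q,\eta)$ involving finitely many squares, let
\[
\Lambda(\mathcal S):=\sum_{Q}\sum_{\iota}\int1_{\mathcal S}(Q,\eta_{\iota,z})\,I_{Q}(\eta_{\iota,z};\iota,z)\,dz .
\]

By dominated convergence we may replace $1/t$ in \eqref{form} by $\sum_{Q\in\mathcal Q}K_{Q}$. Here $\mathcal Q$ consists of the dyadic squares of side at least $2^{-N}$ in $[-2^{N},2^{N}]^{2}$, and our bounds must not depend on $N$. Next write the $w_{\iota}(t)$, independently for each $\iota$, as averages of functions $c_{\iota}e^{i\tau_{\iota}(x+y+z)}$ with $|c_{\iota}|\lesssim1$. These factors can be absorbed into $f_{\iota}$ and $g_{\iota}$. So it suffices to bound $\Lambda(\mathcal Q\times\cP)$.

Let $H_{0}:=|h|$, $H_{1}:=(\sum|f_{\iota}|^{2})^{1/2}$ and $H_{2}:=(\sum|g_{\iota}|^{2})^{1/2}$. Let $a_{v}(Q)$ be the supremum of the $L^{p_{0}}$ averages of $H_{v}$ over all axis-parallel squares containing $Q$. A finite family of dyadic subsquares of a dyadic square $R$ is called \emph{convex with top $R$} if it contains the parent of each of its members other than $R$.

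\begin{prop}\label{local}
Let $\cG$ be convex with top $R_{0}$, and suppose that $a_{0},a_{1},a_{2}\le1$ on $\cG$. Then $|\Lambda(\cG\times\cP)|\lesssim|R_{0}|$.
\end{prop}

This implies Theorem \ref{modulated}. Indeed, let $(q_{0},q_{1},q_{2}):=(r',p,q)$ and normalize $\|H_{v}\|_{q_{v}}=1$. For $(n_{0},n_{1},n_{2})\in\Z^{3}$, consider the $Q\in\mathcal Q$ with $2^{n_{v}-1}<a_{v}(Q)\le2^{n_{v}}$ for all $v$. They split into convex families with disjoint tops. The tops lie in each of the sets $E_{v,n_{v}}:=\{M(H_{v}^{p_{0}})^{1/p_{0}}>2^{n_{v}-1}\}$, where $M$ is the Hardy--Littlewood maximal operator over squares. Grouping the terms according to the largest of the numbers $n_{v}q_{v}$, we get
\[
|\Lambda(\mathcal Q\times\cP)|\lesssim\sum_{n_{0},n_{1},n_{2}}2^{n_{0}+n_{1}+n_{2}}\min_{v}|E_{v,n_{v}}|\lesssim\sum_{v}\sum_{n}2^{nq_{v}}|E_{v,n}|\lesssim1 .
\]

\subsection{Trees, size and mass}
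From now on we work under the hypotheses of Proposition \ref{local}. A \emph{pair} is a couple $(Q,\eta)$ with $Q\subset R_{0}$ dyadic and $\eta\in\cP$.

\begin{defn}
For $A\ge1$, the \emph{tree} with top $R$, center $\zeta$ and width $A$ is
\[
\bT(R,\zeta,A):=\{(Q,\eta):Q\subset R,\ \|\eta-\zeta\|_{Q}\le A\}.
\]
A Borel set $\cD$ of pairs is \emph{hereditary} if the conditions $(Q,\eta)\in\cD$, $Q'\subsetneq Q$ and $\|\eta'-\eta\|_{Q}\le1$ imply $(Q',\eta')\in\cD$.
\end{defn}

Trees are hereditary by \eqref{doubling}. So are unions of hereditary sets, and so is $\cH_{0}:=\{(Q,\eta):Q\notin\cG\}$.

Let $\tchi_{Q}(x,y):=\exp(-(|x-x_{Q}|+|y-y_{Q}|)/\ell(Q))$, where $c_{Q}=(x_{Q},y_{Q})$. Let $h_{\zeta}(x,y):=h(x,y)e^{i\omega_{\zeta}(x,y,0)}$ and $F_{\iota}:=|f_{\iota}|^{2}+|g_{\iota}|^{2}$. In integrals over $\Pi$ we abbreviate $\eta_{\iota,z}$ to $\eta_{\iota}$. The \emph{size} and the \emph{mass} of a pair are
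\[
\sigma(Q,\zeta):=\frac{\|\tchi_{Q}h_{\zeta}\|_{S^{3}}}{\ell(Q)},\qquad m_{A}(Q,\zeta):=\frac1{|Q|}\sum_{\iota}\int_{\Pi}1_{\{\|\eta_{\iota}-\zeta\|_{Q}\le A\}}F_{\iota}\,\tchi_{Q}.
\]
Both are $O(1)$ for $Q\in\cG$. The next proposition is proved in Section 5.

\begin{prop}\label{tree}
Let $\bT=\bT(R,\zeta,A)$, let $\cD\supset\cH_{0}$ be hereditary, and let $\sigma,m>0$. Assume that
\begin{itemize}
\item[(a)] $\sigma(Q,\eta)\le\sigma$ for every pair $(Q,\eta)\notin\cD$;
\item[(b)] $\bT(Q,\zeta,A)\subset\cD$ whenever $Q\subset R$ and $m_{A}(Q,\zeta)>m$.
\end{itemize}
Then $|\Lambda(\bT\setminus\cD)|\lesssim\sigma m|R|\log(2A)$.
\end{prop}

\subsection{Selection of trees}
Let $\mathcal B\subset\cG\times\cP$ and $D,A'\ge1$. Call $(Q,\zeta)$ close to $(Q',\zeta')$ if $DQ\cap DQ'\neq\emptyset$ and $\|\zeta-\zeta'\|_{Q}\le A'$. Select pairs $(Q_{i},\zeta_{i})\in\mathcal B$ successively, each time taking one with a largest square among those not close to any pair already selected. A uniform bound for $\sum|Q_{i}|$ forces the process to stop, since $\cG$ is finite.

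When it stops, every $(Q,\zeta)\in\mathcal B$ is close to some $(Q_{i},\zeta_{i})$ with $\ell(Q_{i})\ge\ell(Q)$. Then $\bT(Q,\zeta,A')\subset\bT(R,\zeta_{i},2A')$, where $R\subset R_{0}$ is one of the $O(D^{2})$ dyadic squares of side $\ell(Q_{i})$ meeting $3DQ_{i}$. We call these the selected trees. Their tops have total area $O(D^{2}\sum|Q_{i}|)$.

\begin{lem}\label{mass}
Let $J\ge1$, $0\le j\le J$ and $A\ge1$. There are finitely many trees of width $CJ^{d}A$, with tops of total area $O(J^{4}2^{j}|R_{0}|)$, whose union contains $\bT(Q,\zeta,A)$ whenever $Q\in\cG$ and $m_{A}(Q,\zeta)>2^{-j}$.
\end{lem}

\begin{proof}
Select from these pairs, with $D=CJ$ and $A'=CD^{d}A$. The complement of $DQ_{i}$ contributes $O(e^{-D/4})\le2^{-J-1}$ to the mass. So the integral of $F$ over
\[
\{(\iota,u):u\in DQ_{i},\ \|\eta_{\iota}-\zeta_{i}\|_{Q_{i}}\le A\}
\]
is at least $2^{-j-1}|Q_{i}|$. By \eqref{doubling} and the selection rule, these sets are disjoint. Hence $\sum|Q_{i}|\lesssim2^{j}\sum_{\iota}\int_{DR_{0}}F_{\iota}\lesssim2^{j}D^{2}|R_{0}|$.
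\end{proof}

\begin{lem}\label{size}
Let $0<\sigma\le\frac12$. The pairs with $Q\in\cG$ and $\sigma(Q,\zeta)>\sigma$ are covered by finitely many trees of width $\sigma^{-C}$, with tops of total area at most $\sigma^{-C}|R_{0}|$.
\end{lem}

\begin{proof}
Let $(Q,\zeta)$ be such a pair, rescale so that $\ell(Q)=1$, and put $D:=C/\sigma$. Since $\|\tchi_{Q}h_{\zeta}\|_{S^{2}}\lesssim1$, we have $\|\tchi_{Q}h_{\zeta}\|_{S^{\infty}}\gtrsim\sigma^{3}$. Split this kernel into unit dyadic squares. As $\tchi_{Q}$ is a tensor product with exponential decay, one of them, $Q'\subset DQ$, satisfies $\|1_{Q'}h_{\zeta}\|_{S^{\infty}}\gtrsim\sigma^{3}$.

Take unit vectors in $L^{2}(\R)$ attaining this norm, and discard the sets on which they exceed $B$ in modulus. These sets have measure at most $B^{-2}$, and $\|h\|_{L^{p_{0}}(Q')}\le D$. By H\"older's inequality the error is $O(DB^{-1+2/p_{0}})$, which is negligible for $B=\sigma^{-C}$. Returning to the original scale, we obtain $\theta\ge\sigma^{C}$, depending only on $\sigma$, and a function
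\[
\Psi=1_{Q'}\,e^{i\omega_{\zeta}(x,y,0)}a(x)b(y),\quad|a|,|b|\le1,\qquad\text{with}\quad\int h\Psi\ge\theta|Q|.
\]

Let $N:=\lceil C(D/\theta)^{2}\rceil$. Run the selection with $D$ and $A'=\sigma^{-C'}$, where $C'$ is large. Let $Q_{i}',\Psi_{i}$ correspond to $(Q_{i},\zeta_{i})$, and consider any finite initial part of the selection. If $i<j$ and $Q_{i}'$ meets $Q_{j}'$, then $Q_{j}'\subset Q_{i}'$ and $\|\zeta_{i}-\zeta_{j}\|_{Q_{j}'}\gtrsim A'D^{-d}$. By \eqref{osc} and the choice of $C'$, this gives $|\langle\Psi_{i},\Psi_{j}\rangle|\le|Q_{j}|/N$.

Define the generation of $j$ to be $\#\{i\le j:Q_{i}'\supset Q_{j}'\}$. The squares $Q_{j}'$ of generation $n$ are disjoint, and their unions $U_{n}$ decrease with $n$. Let $\sum'$ run over the generations $n,\dots,n+N-1$, and let $S:=\sum'|Q_{j}|$. Then $\|\sum'\Psi_{j}\|_{2}^{2}\le3S$ and $\|h\|_{L^{2}(U_{n})}^{2}\le D^{2}|U_{n}|$. Therefore $\theta S\le D|U_{n}|^{1/2}(3S)^{1/2}$, and so
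\[
N|U_{n+N}|\le S\le3(D/\theta)^{2}|U_{n}|\le\tfrac12N|U_{n}|.
\]
It follows that $\sum|Q_{i}|=\sum|U_{n}|\le2N|U_{1}|\le2ND^{2}|R_{0}|$.
\end{proof}

\subsection{Summation over trees}
We now deduce Proposition \ref{local} from Proposition \ref{tree}. For $n\ge1$, let $\cH_{n}$ be the union of $\cH_{n-1}$ and the trees of Lemma \ref{size} with $\sigma=2^{-n}$. Outside $\cH_{n-1}$ the size is $O(2^{-n})$. A pair outside every $\cH_{n}$ has size zero, which forces $h=0$. So it suffices to prove
\begin{equation}\label{level}
|\Lambda(\cH_{n}\setminus\cH_{n-1})|\lesssim n^{C}2^{-n}|R_{0}|.
\end{equation}

We may assume that the trees added at step $n$ have width $2^{J}$ and tops of total area at most $2^{J}|R_{0}|$, where $J=Cn$ is an integer. Call this family $\mathcal F_{J}$. Put $A_{j}:=2^{J}(CJ^{d})^{J-j}$. For $0\le j<J$, let $\mathcal F_{j}$ be the family given by Lemma \ref{mass} with $A=A_{j+1}$. Its trees have width $A_{j}$.

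List the trees of $\mathcal F_{0},\dots,\mathcal F_{J}$, in this order, as $\bT_{1},\bT_{2},\dots$. Put $\cD_{i}:=\cH_{n-1}\cup\bT_{1}\cup\dots\cup\bT_{i-1}$. Then
\[
\Lambda(\cH_{n}\setminus\cH_{n-1})=\sum_{i}\Big(\Lambda(\bT_{i}\setminus\cD_{i})-\Lambda\big(\bT_{i}\setminus(\cD_{i}\cup\cH_{n})\big)\Big).
\]
If $\bT_{i}\in\mathcal F_{j}$, Proposition \ref{tree} applies to both terms, with $\sigma=C2^{-n}$ and $m=C2^{-j}$. Indeed, (b) holds for $Q\notin\cG$ because $\cD_{i}\supset\cH_{0}$. For $Q\in\cG$ it is vacuous if $j=0$, and otherwise it follows from the choice of $\mathcal F_{j-1}$. Thus each $\mathcal F_{j}$ contributes $O(2^{-n}J^{4}|R_{0}|\log A_{0})$. Since $\log A_{0}\lesssim J^{2}$, this proves \eqref{level}.

\section{Proof of Theorem \ref{main}}

By Sections 3 and 4, it remains to prove Proposition \ref{tree}.

\subsection{Strategy of the proof}
Consider the families
\[
\cT:=\{Q\subset R:(Q,\zeta)\notin\cD\},\qquad\cT^{+}:=\{Q\subset R:\bT(Q,\zeta,A)\not\subset\cD\}.
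\]
Each is empty or convex with top $R$, and $\cT\subset\cT^{+}$. We have $\sigma(Q,\zeta)\le\sigma$ on $\cT$ and $m_{A}(Q,\zeta)\le m$ on $\cT^{+}$. The main term is obtained by freezing the polynomial at $\zeta$:
\[
\Lambda_{0}:=\sum_{Q\in\cT}\sum_{\iota}\int1_{\Omega_{Q}}(\iota,z)\,I_{Q}(\zeta;\iota,z)\,dz,\quad\Omega_{Q}:=\{(\iota,z):\|\eta_{\iota,z}-\zeta\|_{Q}\le1\}.
\]
The error term is $\Lambda(\bT\setminus\cD)-\Lambda_{0}$. We estimate both terms by means of
\[
\Sigma:=\sum_{Q\in\cT^{+}}\sum_{\iota}\int_{\Pi}\min\big(1,\|\eta_{\iota}-\zeta\|_{Q}\big)1_{\{\|\eta_{\iota}-\zeta\|_{Q}\le A\}}F_{\iota}\,\tchi_{Q}^{2}.
\]

The \emph{leaves} of a convex family with top $R$ are the maximal dyadic subsquares of $R$ that are not in the family. They partition $R$. We need the following packing property.

\medskip
\noindent(P) \emph{For $D\ge2$ and $i\ge0$, the members $Q$ such that $DQ$ meets $R^{c}$, or meets a leaf of side at least $2^{-i}\ell(Q)$, have total area $O(D^{2}4^{i}|R|)$.}
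\medskip

To see this, suppose that $DQ$ meets a leaf $J$. If $\ell(Q)\le\ell(J)$, then $Q$ is disjoint from $J$, so $DQ$ meets $\partial J$. Such squares of side $\ell$ have total area $O(D^{2}\ell\,\ell(J))$, and summing over $\ell$ gives $O(D^{2}|J|)$. The same count applies to $\partial R$. The squares with $\ell(J)<\ell(Q)\le2^{i}\ell(J)$ have total area $O(D^{2}4^{i}|J|)$. Summing over $J$ proves (P).

\begin{lem}\label{carleson}
We have $\Sigma\lesssim m|R|\log(2A)$.
\end{lem}

\begin{proof}
We have $\tchi_{Q}^{2}\lesssim\sum_{D=2,4,8,\dots}e^{-cD}\tchi_{Q}1_{DQ}$. So it suffices to prove the bound with $\tchi_{Q}1_{DQ}$ in place of $\tchi_{Q}^{2}$, with a loss of $D^{C}$. By \eqref{doubling} there is an $i$ with $4^{i}\sim D^{d}$ such that $\|\cdot\|_{Q'}\le\|\cdot\|_{Q}$ whenever $Q'$ meets $DQ$ and $\ell(Q')\le2^{-i}\ell(Q)$. The squares of $\cT^{+}$ described in (P) contribute $O(D^{C}m|R|)$.

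Let $Q$ be any other square of $\cT^{+}$, and let $u\in DQ$. Then $u$ lies in a leaf $J$ with $\ell(\widehat J)\le2^{-i}\ell(Q)$. If the integrand does not vanish at $(\iota,u)$, it follows that $\|\eta_{\iota}-\zeta\|_{\widehat J}\le A$. Moreover, for fixed $\iota$ and $u$,
\[
\sum_{Q:\,u\in DQ}\min\big(1,\|\eta_{\iota}-\zeta\|_{Q}\big)1_{\{\|\eta_{\iota}-\zeta\|_{Q}\le A\}}\lesssim D^{C}\log(2A).
\]
Indeed, there are $O(D^{2})$ terms at each scale. Their norms agree, up to factors $O(D^{C})$, with the norm on the dyadic square containing $u$, and that norm grows by a factor at least $4$ from one scale to the next. So these squares contribute
\[
\lesssim D^{C}\log(2A)\sum_{J}m_{A}(\widehat J,\zeta)|\widehat J|\lesssim D^{C}m|R|\log(2A).\qedhere
\]
\end{proof}

\subsection{Estimates of the error term}
Let $M_{Q}(\iota,z):=\int(F_{\iota}\tchi_{Q}^{2})(x,-x-z)\,dx$, so that $\int M_{Q}(\iota,z)\,dz=\int_{\Pi}F_{\iota}\tchi_{Q}^{2}$.

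\begin{lem}\label{atom}
For $\eta,\eta'\in\cP$ with $\|\eta'-\eta\|_{Q}\le1$,
\begin{align*}
|I_{Q}(\eta;\iota,z)|&\lesssim\sigma(Q,\eta)M_{Q}(\iota,z),\\
|I_{Q}(\eta';\iota,z)-I_{Q}(\eta;\iota,z)|&\lesssim\|\eta'-\eta\|_{Q}\,\sigma(Q,\eta)M_{Q}(\iota,z).
\end{align*}
\end{lem}

\begin{proof}
Write $\ell=\ell(Q)$ and $(x,y,z)=c_{Q}+\ell v$, with $c_{Q}\in\Pi$ and $v\in\R^{3}$. The function $\ell K_{Q}e^{|v|^{2}/4}$ is uniformly Schwartz in $v$. Each $v$-derivative of $e^{i\omega_{\eta'-\eta}}-1$, including that of order zero, is bounded by $\|\eta'-\eta\|_{Q}$ times a polynomial in $|v|$. By Fourier inversion, both estimates therefore reduce to the first one with $K_{Q}$ replaced by $\ell^{-1}e^{-|v|^{2}/4+i\xi\cdot v}$, uniformly in $\xi$.

This kernel is a tensor product. For fixed $z$, the function $he^{i\omega_{\eta}}$ differs from $h_{\eta}$ by unimodular functions of $x$ and of $y$. So the integral is at most $C\ell^{-1}\|\tchi_{Q}h_{\eta}\|_{S^{\infty}}$ times the product of Gaussian-weighted $L^{2}$ norms of $f_{\iota}(\cdot,z)$ and $g_{\iota}(z,\cdot)$. That product is $O(M_{Q}(\iota,z))$.
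\end{proof}

Choose $0<c_{0}<1$ so that $\|\eta\|_{Q}\le c_{0}$ implies $\|\eta\|_{\widehat Q}\le1$. We compare $\Lambda(\bT\setminus\cD)$ with $\Lambda_{0}$ pair by pair. All squares that occur lie in $\cT^{+}$.

The pairs with $\|\eta-\zeta\|_{Q}>c_{0}$ contribute $O(\sigma\Sigma)$ to either sum, by the first estimate of Lemma \ref{atom}. The pairs with $\|\eta-\zeta\|_{Q}\le c_{0}$ that occur in both sums contribute $O(\sigma\Sigma)$ to the difference, by the second estimate. Two cases with $\|\eta-\zeta\|_{Q}\le c_{0}$ remain.
\begin{itemize}
\item If $(Q,\eta)\in\cD$ and $Q\in\cT$, then heredity shows that no child of $Q$ is in $\cT$.
\item If $(Q,\eta)\notin\cD$ and $Q\notin\cT$, then heredity shows that $Q=R$ or $\widehat Q\in\cT$.
\end{itemize}
In each case the squares are pairwise disjoint, so they contribute $O(\sigma m|R|)$. Thus
\begin{equation}\label{errorterm}
|\Lambda(\bT\setminus\cD)-\Lambda_{0}|\lesssim\sigma(m|R|+\Sigma).
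\end{equation}

\subsection{The matrix energy}
Indices $v,w$ are taken modulo $3$. Let $X_{0}=X_{1}=\R$, and let $X_{2}$ be the space of the variables $(\iota,z)$. The factor $e^{i\omega_{\zeta}(x,y,z)-i\omega_{\zeta}(x,y,0)}$ can be absorbed into $f_{\iota}$ and $g_{\iota}$ without changing $F_{\iota}$. Then $\Lambda_{0}$ is a form in three kernels $h_{\zeta},f,g$, defined on $X_{v}\times X_{v+1}$ for $v=0,1,2$.

The form $\Lambda_{0}$, the sum $\Sigma$, and the finitely many sizes and masses at $\zeta$ depend continuously on these kernels in $L^{2}$. So we may assume that each $X_{v}$ contains finitely many disjoint cells of finite positive measure, and that the kernels are constant on products of cells and vanish elsewhere. We may also assume that each cell of $X_{2}$ involves one $\iota$, and lies inside or outside each $\Omega_{Q}$. The kernels are then finite matrices $\mathsf k_{0},\mathsf k_{1},\mathsf k_{2}$.

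Fix $Q\in\cT$, and keep only those cells of $X_{2}$ which lie in $\Omega_{Q}$. Let $\alpha=(\alpha_{0},\alpha_{1},\alpha_{2})$ be one of the three permutations of $(1,1.1,1.1)$. For $u\in\R^{3}$ and $s>0$, let $W_{v}$ be the diagonal matrix with entries $\int_{E}G_{\alpha_{v}s}(x-u_{v})\,dx$, where $E$ runs over the cells of $X_{v}$. Writing $\partial_{v}=\partial/\partial u_{v}$, define
\[
A_{v}:=W_{v}^{1/2}\mathsf k_{v}W_{v+1}^{1/2},\qquad R_{v}:=[\,A_{v}\ \ A_{v-1}^{*}\,],\qquad e_{v}:=\|R_{v}\|_{S^{3}}^{3},\qquad e:=\sum_{v}e_{v}.
\]
Let $\dot W_{v}$ be the diagonal matrix with entries $\partial_{v}\int_{E}G_{s}(x-u_{v})\,dx$, and put $\tau_{Q}:=\tr(\dot W_{0}\mathsf k_{0}\dot W_{1}\mathsf k_{1}\dot W_{2}\mathsf k_{2})$. Then
\begin{equation}\label{mainabs}
|\Lambda_{0}|\le\sum_{Q\in\cT}\int_{|Q|/4}^{|Q|}\int_{Q}\sqrt s\,|\tau_{Q}|\,du\,ds .
\end{equation}

Let $S\ge0$ have eigenvalues $\lambda_{i}^{2}$, and let $Y$ be Hermitian with range contained in that of $S$. In an eigenbasis of $S$ put
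\[
H_{S}(Y):=\sum_{\lambda_{i},\lambda_{j}>0}\frac{|Y_{ij}|^{2}}{\lambda_{i}+\lambda_{j}}=\sup_{Z=Z^{*}}\big(2\tr(YZ)-2\tr(S^{1/2}Z^{2})\big).
\]
The Hessian of $S\mapsto\tr S^{3/2}$ is $\frac32H_{S}$. Since the square root is operator monotone,
\begin{equation}\label{monotone}
S\le aS'\quad\Longrightarrow\quad H_{S'}(Y)\le\sqrt a\,H_{S}(Y).
\end{equation}
Put $S_{v}:=R_{v}^{*}R_{v}$, let $S_{v}^{\circ}:=A_{v}^{*}A_{v}\oplus A_{v-1}A_{v-1}^{*}$ be its block diagonal part, and let $\mathfrak D_{\alpha}:=\sum_{v}H_{S_{v}^{\circ}}(\partial_{v}S_{v})$.

\begin{lem}\label{energy}
We have $\sqrt s\,|\tau_{Q}|\lesssim\sum_{\alpha}\mathfrak D_{\alpha}$. Moreover, for each $\alpha$ and $u\in\Pi$,
\begin{equation}\label{dissipation}
\tfrac3{40}\mathfrak D_{\alpha}\le-\partial_{s}e+\operatorname{div}_{\Pi}\mathbf V,
\end{equation}
where the components of $\mathbf V$ are fixed linear combinations of the $\partial_{w}e_{v}$.
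\end{lem}

\begin{proof}
Let bars refer to the choice $\alpha=(1.1,1.1,1.1)$, and put $D_{v}:=\bar W_{v}^{-1}\dot W_{v}$. Then $\|D_{v}\|_{S^{\infty}}\lesssim s^{-1/2}$ and $\tau_{Q}=\tr(D_{0}\bar A_{0}D_{1}\bar A_{1}D_{2}\bar A_{2})$. Insert the singular value decompositions of the three $\bar A_{v}$. Split the resulting sum according to which singular value is largest, breaking ties by the index $v$. By cyclic symmetry it suffices to treat the part where the largest one belongs to $\bar A_{0}=\sum_{i}a_{i}\xi_{i}\eta_{i}^{*}$. This part equals
\[
\sum_{i}a_{i}\,\eta_{i}^{*}D_{1}\bar A_{1}^{(i)}D_{2}\bar A_{2}^{(i)}D_{0}\xi_{i},
\]
where $\bar A_{v}^{(i)}$ retains only singular values that are at most $a_{i}$. It is bounded by
\[
\|D_{2}\|_{S^{\infty}}\sum_{i}a_{i}\big(|\bar A_{2}^{(i)}D_{0}\xi_{i}|^{2}+|\bar A_{1}^{(i)*}D_{1}\eta_{i}|^{2}\big).
\]
Let $b_{j}$ be the singular values of $\bar A_{2}$. In the bases of singular vectors,
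\[
\sum_{i}a_{i}|\bar A_{2}^{(i)}D_{0}\xi_{i}|^{2}\le2\sum_{i,j}\frac{|(\bar A_{2}D_{0}\bar A_{0})_{ji}|^{2}}{a_{i}+b_{j}}\le H_{\bar S_{0}^{\circ}}(\bar R_{0}^{*}D_{0}\bar R_{0}),
\]
because $\bar A_{2}D_{0}\bar A_{0}$ is an off-diagonal block of $\bar R_{0}^{*}D_{0}\bar R_{0}$. The other sum is treated in the same way, with the index $1$ in place of $0$. Now for the permutation $\alpha$ with $\alpha_{v}=1$ we have $\partial_{v}S_{v}=\bar R_{v}^{*}D_{v}\bar R_{v}$ and $S_{v}^{\circ}\le2\bar S_{v}^{\circ}$. So \eqref{monotone} proves the first claim.

For the second claim, fix $\alpha$ and $v$, and let $\pm$ stand for $v\pm1$. The matrix $S_{v}$ is linear in $W_{v}$. The matrix $U_{v}:=R_{v}R_{v}^{*}=A_{v}A_{v}^{*}+A_{v-1}^{*}A_{v-1}$ is linear in the pair $(W_{+},W_{-})$. In each case the range does not depend on these positive weights. So $e_{v}=\tr S_{v}^{3/2}=\tr U_{v}^{3/2}$ is smooth. Put
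\[
H^{v}_{v}:=H_{S_{v}}(\partial_{v}S_{v}),\qquad H^{v}_{\pm}:=H_{U_{v}}(\partial_{\pm}U_{v}).
\]
The heat equation $\partial_{s}W_{w}=\frac12\alpha_{w}\partial_{w}^{2}W_{w}$, the chain rule and the Cauchy--Schwarz inequality give
\[
\partial_{s}e_{v}=\sum_{w}\frac{\alpha_{w}}2\Big(\partial_{w}^{2}e_{v}-\frac32H^{v}_{w}\Big),\qquad\partial_{+}\partial_{-}e_{v}\le\frac34\big(H^{v}_{+}+H^{v}_{-}\big).
\]
We have $\partial_{w}^{2}-\partial_{+}\partial_{-}=(\partial_{w}-\partial_{+})\partial_{w}+(\partial_{w}-\partial_{-})\partial_{+}$, and the derivatives in parentheses are tangent to $\Pi$. Since $\sum\alpha_{w}=3.2$ and $\alpha_{w}\ge1$, we obtain
\[
\partial_{s}e\le\operatorname{div}_{\Pi}\mathbf V+\frac34\sum_{v}\Big(0.6\big(H^{v}_{+}+H^{v}_{-}\big)-H^{v}_{v}\Big).
\]
By \eqref{monotone},
\[
H^{v}_{+}\le H_{A_{v}A_{v}^{*}}\big(\partial_{v+1}(A_{v}A_{v}^{*})\big),\qquad H^{v}_{-}\le H_{A_{v-1}^{*}A_{v-1}}\big(\partial_{v-1}(A_{v-1}^{*}A_{v-1})\big).
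\]
As $v$ varies, the right sides are exactly the contributions of the six diagonal blocks to $\mathfrak D_{\alpha}$. So $\sum_{v}(H^{v}_{+}+H^{v}_{-})\le\mathfrak D_{\alpha}$. Also $S_{v}\le2S_{v}^{\circ}$, so $\sum_{v}H^{v}_{v}\ge2^{-1/2}\mathfrak D_{\alpha}\ge0.7\,\mathfrak D_{\alpha}$. This proves \eqref{dissipation}.
\end{proof}

\subsection{Estimates of the main term}
We prove
\begin{equation}\label{mainterm}
|\Lambda_{0}|\lesssim\sigma(m|R|+\Sigma),
\end{equation}
using only the size and mass bounds on $\cT$. Dividing $h$ by $\sigma$ and $f,g$ by $\sqrt m$, we may assume that $\sigma=m=1$.

Let $Q\in\cT$ and $\ell=\ell(Q)$. Let $u$ lie in the closure of $Q$, and let $\ell^{2}/4\le s\le\ell^{2}$. By the Cauchy--Schwarz inequality, the entries of both $W_{v}$ and $\ell^{2}(\partial_{v}W_{v}^{1/2})^{2}$ are dominated by $\ell^{-1}\int_{E}\exp(-c|x-u_{v}|^{2}/\ell^{2})\,dx$. Multiplying a kernel by bounded functions of either variable increases its Schatten norms by at most a bounded factor. So the size and mass bounds give
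\begin{equation}\label{Abounds}
\|A_{0}\|_{S^{3}}+\ell\|\nabla A_{0}\|_{S^{3}}\lesssim1,\qquad\|A_{v}\|_{S^{2}}+\ell\|\nabla A_{v}\|_{S^{2}}\lesssim1\quad(v=1,2).
\end{equation}
Hence $e_{v}+\ell|\nabla e_{v}|\lesssim1$.

Write $e^{Q}$ and $\mathbf V^{Q}$ to show the dependence on $\Omega_{Q}$. Integrate \eqref{dissipation} over $Q\times[|Q|/4,|Q|]$ and sum over $Q\in\cT$. By \eqref{mainabs} and Lemma \ref{energy}, it suffices to bound the three kinds of boundary terms that result.

\emph{Faces on which $s$ is constant.} These give
\[
\sum_{Q\in\cT}\int_{Q}\big(e^{Q}(u,|Q|/4)-e^{Q}(u,|Q|)\big)\,du .
\]
If $Q'\in\cT$ is a child of $Q$, then $\Omega_{Q}\subset\Omega_{Q'}$ by \eqref{doubling}. Adding rows or columns does not decrease a Schatten norm, so $e^{Q}(u,|Q|/4)\le e^{Q'}(u,|Q'|)$. The sum is therefore at most the contribution of the leaves of $\cT$, which is $O(|R|)$.

\emph{Free edges.} Suppose that the neighbor of $Q$ of the same size across an edge is not in $\cT$. That edge contributes $O(\ell^{2}\cdot\ell\cdot\ell^{-1})=O(|Q|)$. By (P), the total is $O(|R|)$.

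\emph{Shared edges.} An edge shared by two squares $Q,Q'\in\cT$ of side $\ell$ contributes at most $C\ell^{3}\sup|\mathbf V^{Q}-\mathbf V^{Q'}|$. Let $e_{v}^{\cap}$ be the energy formed with $\Omega_{Q}\cap\Omega_{Q'}$. We claim that
\begin{equation}\label{lateral}
\ell^{3}|\nabla(e_{v}^{Q}-e_{v}^{\cap})|\lesssim\mu:=\sum_{\iota}\int1_{\Omega_{Q}\setminus\Omega_{Q'}}(\iota,z)M_{Q}(\iota,z)\,dz .
\end{equation}

Let $B:=R_{v}$ if $v=2$, and $B:=R_{v}^{*}$ otherwise. In both cases the cells of $X_{2}$ index rows of $B$. Let $B^{1}$ consist of the rows belonging to $\Omega_{Q}\setminus\Omega_{Q'}$, and let $B_{\theta}$ be $B$ with these rows multiplied by $\theta$. Then
\[
e_{v}^{Q}-e_{v}^{\cap}=\int_{0}^{1}3\theta\,\tr\big(|B_{\theta}|\,B^{1*}B^{1}\big)\,d\theta .
\]
By \eqref{Abounds} and Theorem \ref{davies}, $\||B_{\theta}|\|_{S^{3}}+\ell\|\nabla|B_{\theta}|\|_{S^{3}}\lesssim1$. The argument for \eqref{Abounds} also gives $\|B^{1}\|_{S^{2}}^{2}+\ell^{2}\|\nabla B^{1}\|_{S^{2}}^{2}\lesssim\ell^{-2}\mu$. The product rule now proves \eqref{lateral}. The same bound holds with $Q$ and $Q'$ exchanged.

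On $\Omega_{Q}\setminus\Omega_{Q'}$ we have $c\le\|\eta_{\iota,z}-\zeta\|_{Q}\le1$, by \eqref{doubling}. So all the shared edges together contribute $O(\Sigma)$. This proves \eqref{mainterm}.

\subsection{Conclusions}
The estimates \eqref{errorterm} and \eqref{mainterm}, together with Lemma \ref{carleson}, give
\[
|\Lambda(\bT\setminus\cD)|\lesssim\sigma(m|R|+\Sigma)\lesssim\sigma m|R|\log(2A).
\]
This is Proposition \ref{tree}. By Section 4 it implies Theorem \ref{modulated}, and by Section 3 Theorem \ref{main} follows. \qed

\end{document}
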